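\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hn}{\hat\nabla}
\newcommand{\tn}{\tilde\nabla}
\newcommand{\bn}{\bar\nabla}
\newcommand{\wn}[1]{\llbracket #1\rrbracket}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Stability of special holonomy vacua in supergravity}
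\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a closed Riemannian spin manifold with a parallel spinor and vanishing first Betti number. We study the product of $K$ with four-dimensional Minkowski space as a solution of the bosonic equations of eleven-dimensional, type IIA and type IIB supergravity. We prove that it is nonlinearly stable. Small perturbations of the metric and of all fluxes, with a Schwarzschild end and with arbitrary dependence on $K$, have causally geodesically complete developments which return to the product. This applies to the $\mathrm G_2$ compactifications of eleven-dimensional supergravity and to the Calabi--Yau compactifications of both type II theories.
\end{abstract}

\maketitle

\section{Summary of the results}

Let $(K,k)$ be a closed connected Riemannian spin manifold with a non-zero parallel spinor, and assume $b_1(K)=0$. The product $\R^{1+3}\times K$, with all fluxes set to zero, is a supersymmetric solution of type II supergravity if $\dim K=6$, and of eleven-dimensional supergravity if $\dim K=7$. We call it the \emph{vacuum}. Penrose \cite{Pe} argued that extra dimensions of this kind are classically unstable. Whether the vacuum is stable under the supergravity equations has remained an open problem.

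The closest results omit either the fluxes or gravity. Andersson, Blue, Wyatt and Yau \cite{ABWY} proved that $\R^{1+n}\times K$ is stable under the equation $\Ric=0$ when $n\ge9$. They conjectured stability for $n=3$ and left the supergravity equations for future work. Huneau, Stingo and Wyatt \cite{HSW} treated $\Ric=0$ near $\R^{1+3}\times S^1$. Ettinger \cite{Et} solved an equation for the three-form of eleven-dimensional supergravity with gravity turned off, and Chen and Wang \cite{CW} studied a nonlinear wave equation on a cosmological supersymmetric background.

Ammann, Kr\"oncke, Wei\ss{} and Witt \cite{AKWW} showed that holonomy is rigid under Ricci-flat deformations of $k$, and deduced that these deformations form a smooth manifold. We use their result at every point of four-dimensional spacetime. It allows us to let the internal metric move along this manifold, while the number of massless fields stays fixed and all other fields keep a positive mass. In the resulting variables the slowly decaying interactions disappear from the equations for the massless fields.

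We prove stability for a class of Einstein--flux systems, see Theorem~\ref{main}. The class contains the three supergravity theories, see Corollary~\ref{sugra}. The main step is Proposition~\ref{hyp}, a stability theorem for data on a hyperboloid.

\section{Supergravity vacua}

{\bf Conventions.} Spacetimes are oriented and time-oriented, of signature $(-,+,\dots,+)$ and dimension $4+d$, where $d=\dim K$. Initial data are smooth. We write $(\Hy,\gamma)$ for hyperbolic $3$-space.

\bigskip

Following Cremmer, Julia, L\"u and Pope \cite{CJLP}, we list every field strength together with its Hodge dual. A \emph{flux system} is a system of equations
\begin{equation}\label{sys}
\Ric^g=T(F,F),\qquad dF^i=Q^i(F,F),\qquad *F^i=\pm F^{i'}
\end{equation}
for a Lorentzian metric $g$ and a finite family $F=(F^i)$ of real forms of fixed degrees $p_i\ge1$. Here $i\mapsto i'$ is an involution, and the signs are fixed and compatible with the sign of $**$. Each $Q^i$ is a linear combination, with constant coefficients, of products $F^j\wedge F^l$. The symmetric tensor $T$ is a linear combination of metric contractions of $F\otimes F$ and $g\otimes F\otimes F$. We require two compatibility conditions.
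\begin{enumerate}[(C1)]
\item For arbitrary $F$, the form $d(Q^i(F,F))$ is a linear combination of the forms $F^j\wedge(dF^l-Q^l(F,F))$.
\item If the last two equations of \eqref{sys} hold, then $T-\frac12(\tr_gT)g$ is divergence-free.
\end{enumerate}
The supergravity equations are put in this form in Section~\ref{appl}.

An \emph{initial data set} on a manifold $\Sigma$ consists of a metric $g_\Sigma$, a second fundamental form $\II$ and forms $B^i$, which are to be the pull-backs of the $F^i$. By duality they determine $F$ along $\Sigma$. They must satisfy $dB^i=Q^i(B,B)$ and the Einstein constraints. The \emph{Schwarzschild data} of mass $\mathfrak m$ are
\[
g_\Sigma=(1-2\mathfrak m/r)^{-1}dr^2+r^2g_{S^2}+k,\qquad \II=0,\qquad B=0 .
\]
For $\mathfrak m=0$ these are the data of the vacuum. Inside the future light cone of a point of Minkowski space, the vacuum metric takes the Milne form
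\[
\hat g=-ds^2+s^2\gamma+k\qquad\text{on }(0,\infty)\times\Hy\times K .
\]
Pointwise norms are taken with respect to $ds^2+s^2\gamma+k$.

\begin{theorem}[Stability of the vacuum]\label{main}
Let $(K,k)$ be a closed connected Riemannian spin manifold with a non-zero parallel spinor and $b_1(K)=0$. Fix a flux system and $R>0$. There is an integer $N_0$, and for every $\eps>0$ there is $\delta>0$, with the following property.

Suppose that an initial data set on $\R^3\times K$ agrees for $r\ge R$ with Schwarzschild data of mass $|\mathfrak m|\le\delta$, and is $\delta$-close to the data of the vacuum in $H^{N_0}(\{r\le2R\}\times K)$. Then it has a globally hyperbolic development $(g,F)$ which is causally geodesically complete. The future of an asymptotically hyperboloidal slice can be identified with $[4R,\infty)\times\Hy\times K$ in such a way that
\[
|g-\hat g|\le\eps\,\frac{\log^{14}(2+s)}{s},\qquad \bigl|g|_{TK}-k\bigr|\le\frac{\eps}{s},\qquad |F|\le\frac{\eps}{s^{3/2}} .
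\]
\end{theorem}

The condition on the end is the one used in \cite{ABWY}. No symmetry is assumed, and the theorem includes the case $F=0$. We do not treat general asymptotically flat ends, internal spaces with $b_1(K)>0$, or Yang--Mills fields.

\section{Rigidity of the massless spectrum}\label{spec}

The metric $k$ is Ricci-flat. Let $L$ be its Lichnerowicz Laplacian. On forms this is the Hodge Laplacian, and on symmetric $2$-tensors it is $\nabla^*\nabla-2\mathring R$. Let $Z$ be its kernel on symmetric $2$-tensors. As $L$ commutes with trace and divergence and $b_1(K)=0$, the elements of $Z$ are divergence-free and have constant trace. Dai, Wang and Wei \cite{DWW} proved that $L\ge0$ in the presence of a parallel spinor.

\begin{theorem*}[Deformations of metrics with parallel spinors, {\cite[Corollaries 3 and 4]{AKWW}}]
Let $(K,k)$ be a closed spin manifold with a non-zero parallel spinor. Then every metric in a smooth Ricci-flat family through $k$ has a non-zero parallel spinor. The premoduli space of Ricci-flat metrics is a smooth manifold near $k$. Its tangent space at each point consists of all infinitesimal Ricci-flat deformations and rescalings.
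\end{theorem*}

For irreducible holonomy this goes back to earlier work, see \cite{No} and the references there.

\begin{lemma}\label{mod}
There is a smooth family of Ricci-flat metrics $k_\phi=k+\phi+O(|\phi|^2)$, defined for small $\phi\in Z$, with the following properties. On forms and on symmetric $2$-tensors, the Lichnerowicz Laplacian $L_\phi$ of $k_\phi$ is non-negative, and the $L^2(k_\phi)$-orthogonal projection $\Pi_\phi$ onto its kernel depends smoothly on $\phi$. In particular $M_\phi=L_\phi+\Pi_\phi$ is uniformly positive.
\end{lemma}

\begin{proof}
Parametrize the Ricci-flat metrics in Ebin's slice at $k$ by their tangent space $Z$. Each $k_\phi$ has a parallel spinor, so $L_\phi\ge0$. On symmetric $2$-tensors the dimension of $\ker L_\phi$ is that of the premoduli space, and on forms it is a Betti number. Hence it is constant, and $\Pi_\phi$ is smooth.
\end{proof}

We drop the index $\phi$ when $\phi=0$.

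Put $X=\Hy\times K$. We identify $TM$, for $M=[1,\infty)\times X$, with $\R\oplus T\Hy\oplus TK$ by means of $\partial_s$ and multiplication by $s^{-1}$ on $T\Hy$. Tensors then become $s$-dependent sections of fixed bundles over $X$, and $\hat g$ becomes $\eta\oplus k$, where $\eta=\operatorname{diag}(-1,1,1,1)$. Indices $\mu=(0,i)$ refer to the base $\R\oplus T\Hy$, and capital indices to $TK$. Let $D$ and $\nabla$ be the derivatives of the product connection along $\Hy$ and $K$. Set
\[
\Delta=D^iD_i,\qquad \partial=(\partial_s,s^{-1}D),\qquad \bn=(s^{-1}D,\nabla).
\]
The Levi-Civita connection of $\hat g$ is given by $\hn_0=\partial_s$, $\hn_A=\nabla_A$ and
\begin{equation}\label{conn}
\hn_i=s^{-1}(D_i+\Gamma_i),\qquad(\Gamma_i\xi)_0=-\xi_i,\quad(\Gamma_i\xi)_j=-\delta_{ij}\xi_0,\quad(\Gamma_i\xi)_A=0
\end{equation}
on covectors $\xi$. The operators $L_\phi$ and $\Pi_\phi$ act along $K$ and ignore base indices. Since $b_1(K)=0$, the projection $\Pi_\phi$ annihilates the mixed components $(\mu A)$ of a symmetric $2$-tensor.

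Let $w=g-\hat g$ be small. At each point of $[1,\infty)\times\Hy$, the implicit function theorem gives a unique splitting
\begin{equation}\label{split}
g=G+\psi,\qquad G=(\eta+h)\oplus k_\phi,\qquad\Pi_\phi\psi=0,
\end{equation}
where $h$ is a symmetric tensor on the base, constant along $K$. The pair $u=(h,\phi)$ is a smooth function of $w|_K\in L^2(K)$. We also regard it as the element $h\oplus\phi$ of $\ker L$. Choose a smooth basis $\omega_\alpha(\phi)$ of the $k_\phi$-harmonic forms, and split each flux as
\[
F=\sum_\alpha f^\alpha\wedge\omega_\alpha(\phi)+\chi,\qquad\Pi_\phi\chi=0 .
\]
The $f^\alpha$ are forms on the base. The massless fields are $u$ and $f$, and the massive fields are $z=(\psi,\chi)$.

\section{The equations near the vacuum}

Let $\tn$ be the torsion-free connection obtained from $\hn$ by adding the tensor $\Gamma(k_\phi)-\Gamma(k)$, all of whose indices lie along $K$. Put $H=h+\frac12(\tr_k\phi)\eta$, and write
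\[
\alpha=H_{00},\qquad\zeta_i=H_{0i},\qquad C_{ij}=H_{ij},\qquad\theta=\tr_\gamma C .
\]
Define vector fields $V$ and $Y$ by
\[
V^c=g^{ab}\bigl(\Gamma(g)-\tilde\Gamma\bigr)^c_{ab},\qquad sY_0=-(\alpha+\theta),\quad sY_i=-2\zeta_i,\quad Y_A=0,
\]
where the index of $Y$ is raised with $\eta$. Our gauge condition is $V=Y$. The use of a gauge source to improve the linearized equations is inspired by Ringstr\"om \cite{Ri}.

We write $\|\cdot\|_j$ for the $H^j$ norm on $(X,\gamma+k)$, or on $\Hy$ for massless fields, and $|\cdot|_\infty$ for the supremum on a slice.

\begin{lemma}\label{local}
Let $N$ be large. Consider an initial data set on $X$ such that $g_\Sigma-(\gamma+k)$, $\II-\gamma$ and $B$ lie in all Sobolev spaces and are small in $H^{N+1}\times H^N\times H^N$. Then \eqref{sys} has a solution with these data and with $V=Y$ on some $[1,s_*)\times X$, and $w$, $\partial_sw$, $F$ lie in all Sobolev spaces. The solution extends as long as $w$ stays small and $\|w\|_{N+1}+\|\partial_sw\|_N+\|F\|_N$ stays bounded.
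\end{lemma}

\begin{proof}
Put $W=V-Y$, and let $\nu$ be the unit normal of the slices. Impose the duality relations, and solve
\[
2\Ric^g-\Lie_Wg=2T(F,F),\qquad\iota_\nu\bigl(dF^i-Q^i(F,F)\bigr)=0 .
\]
The first equation is a quasilinear wave equation. The terms containing $u$ are non-local along $K$, but they involve at most one derivative of $g$ and obey the usual product estimates. The second equation is the evolution part of Maxwell's equations for forms, and is symmetric hyperbolic. So the standard iteration \cite{Ka} gives existence and the continuation criterion. At $s=1$ we take $g=-ds^2+g_\Sigma$, and we choose $\partial_sg_{0a}$ so that $W=0$. This is possible because $u$ is already determined by $g$ on that slice.

Let $\mathcal C=dF-Q(F,F)$. It vanishes at $s=1$, and by (C1) it satisfies the linear transport equation $\Lie_\nu\mathcal C=\iota_\nu d\mathcal C=O(\mathcal C)$. So $\mathcal C=0$. By (C2) and the Bianchi identity, $W$ then solves a homogeneous linear wave equation. Its Cauchy data vanish by the Einstein constraints. Thus $W=0$.
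\end{proof}

We collect the first order quantities as
\[
\Psi=(\psi,\partial\psi,\nabla\psi,\chi),\qquad v=(\partial u,s^{-1}u),\qquad\Theta=(\Psi,v,f).
\]
Note that $u$ itself is not part of $\Theta$. Let $\Theta^{(2)}$ be the list of all derivatives of $\Theta$ of order at most two with respect to $\partial_s$, $D$ and $\nabla$.

The symbols $\cc\,a$ and $a*b$ denote expressions which are linear in $a$, respectively bilinear in $a$ and $b$, and which are built from two operations. One is integration over $K$. The other is contraction with tensors that depend smoothly on $s^{-1}\in[0,1]$, on the point of $K$ and on the values of $u$ and $\Theta$, and that are otherwise parallel along $\Hy$. For example, $\Pi\psi=(\Pi-\Pi_\phi)\psi=\phi*\psi$, and hence
\begin{equation}\label{upi}
u=\Pi w+\phi*(\phi,\psi),\qquad\partial u=\Pi\,\partial w+(\phi,\Theta)*\Theta .
\end{equation}
Finally, a prime denotes $s\partial_s$, and we put
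\[
\cW a=-a''-2a'+\Delta a,\qquad n=-1/(\eta+h)^{00}.
\]

\begin{lemma}\label{struct}
A solution of \eqref{sys} with $V=Y$ and small $w$ satisfies the following equations.
\begin{enumerate}[(i)]
\item There is a fixed parallel linear combination $\Lambda w$ of $\partial w$, $s^{-1}w$ and their images under $\Pi$ such that
\[
g^{\mu\nu}\partial_\mu\partial_\nu w+2g^{\mu A}\partial_\mu\nabla_A\psi+g^{AB}\nabla_A\nabla_B\psi+2\mathring R\psi=s^{-1}\Lambda w+(\phi,\Theta)*\Theta .
\]
\item $\partial_s\Theta=\cc\,(\Theta,\bn\Theta)$.
\item Let $a$ be one of $\alpha,\ \zeta,\ \theta,\ C-\frac13\theta\gamma,\ \phi$, and let $\mu_a=4,\,2,\,4,\,-2,\,0$ respectively. Then
\[
(\cW-\mu_a)a=s^2S,\qquad S=\Theta*(\Theta,\bn\Theta)+v*Dv .
\]
\item The massive fields satisfy $\partial_s^2z+3s^{-1}\partial_sz+nM_\phi z=\mathcal R$, where
\[
\mathcal R=s^{-2}\cc\,(z,Dz,D^2z)+\phi*v+\Theta^{(2)}*\Theta^{(2)} .
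\]
\item The exterior derivative and the Milne codifferential of each $f^\alpha$ have the form $\Theta^{(2)}*\Theta^{(2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
DeTurck's formula for the connection $\tn$ reads
\[
-2\Ric^g+\Lie_Vg=g^{ab}\tn_a\tn_bg+\tn g*\tn g+\rho_g(\tilde R),
\]
where $\rho_g(\tilde R)$ is a contraction of the curvature of $\tn$ with $g$ and $g^{-1}$. We have $\tn_AG=0$ and $\tn_\mu G=\cc\,v$. Hence $\tn g=\cc\,\Theta$. Also $g^{-1}-G^{-1}=\cc\,\psi$ and $T(F,F)=\Theta*\Theta$.

The Milne metric is flat. So $\tilde R$ is the sum of the curvature of $k_\phi$ and the mixed term $\partial_\mu\Gamma(k_\phi)$. Since $k_\phi$ is Ricci-flat, the first contributes $2\mathring R_\phi\psi+\psi*\psi$ to $\rho_g(\tilde R)$. The second contributes $b(\phi)\partial\phi+\psi*v$. Here $b(\phi)\partial\phi$ is made of traces of $\partial_\mu\Gamma(k_\phi)$, so it has only mixed components. At $\phi=0$ these traces are combinations of the divergence of $\partial_\mu\phi$ and the differential of its trace. Thus $b(0)=0$. Finally, $\Lie_Yg=\Lie_Y\eta+\Theta*\Theta$.

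(i) Insert all this into $-2\Ric^g+\Lie_Vg=-2T+\Lie_Yg$. Replacing $\tn_A$ by $\nabla_A$ and $\mathring R_\phi$ by $\mathring R$ costs $(\phi,\Theta)*\Theta$. The linear terms coming from \eqref{conn} and from $\Lie_Y\eta$ form $s^{-1}\Lambda w$, by \eqref{upi}.

(ii) Solve (i) for $\partial_s^2w$, solve the flux equations for $\partial_sF$, and differentiate the splittings.

(iii) Put $\Box_h=(\eta+h)^{\mu\nu}\hn_\mu\hn_\nu$ and $\Box=\Box_0$. If we keep $\tn$ and use (ii) in the nonlinear terms, the equation becomes
\begin{equation}\label{master}
\Box_hG+\Box_h\psi-L_\phi\psi+b(\phi)\partial\phi-\Lie_Y\eta=\mathcal Q,
\end{equation}
where $\mathcal Q$ stands for any term $\Theta*(\Theta,\bn\Theta)$. Apply $\Pi_\phi$. It annihilates $L_\phi\psi$ and $b(\phi)\partial\phi$. Differentiating $\Pi_\phi\psi=0$ twice gives $\Pi_\phi\Box_h\psi=\mathcal Q$. The map $\Pi_\phi\circ dk_\phi:Z\to\ker L_\phi$ is an isomorphism by Lemma~\ref{mod}. Therefore
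\begin{equation}\label{slow}
\Box_hh-\Lie_Y\eta=\mathcal Q,\qquad\Box_h\phi=\mathcal Q .
\end{equation}
It follows that $\partial_s^2u=s^{-1}\cc\,(v,Dv)+\mathcal Q$. As $s^{-1}h$ is part of $v$, replacing $\Box_h$ by $\Box$ costs $v*Dv+\mathcal Q$. So $\Box\phi$ and $\Box H-\Lie_Y\eta$ have the form of $S$. Since $s^2\Box\phi=\cW\phi$, this proves (iii) for $\phi$.

Put $\Xi=\dv_\eta H-\frac12d\tr_\eta H-Y$. Average the base components of $V=Y$ over $K$. The terms linear in $u$ give $\Xi$. The terms linear in $\psi$ are divergences along $K$, or are determined by $\Pi\psi=\phi*\psi$ and its first derivatives. Hence $\Xi=(u,\psi)*\Theta$, and $s^{-1}\Xi=\Theta*\Theta$.

By \eqref{conn} we have $s^2\Box=\cW+2\Gamma_iD_i+\Gamma_i\Gamma_i$. A direct computation now gives
\[
\begin{array}{c|l|l}
&s^2\,\Box H&s^2\,\Lie_Y\eta\\\hline
00&\cW\alpha-4\dv\zeta+6\alpha+2\theta&-2(\alpha+\theta)'+2(\alpha+\theta)\\
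0i&\cW\zeta-2\dv C-2D\alpha+6\zeta&-2\zeta'+4\zeta-D(\alpha+\theta)\\
ij&\cW C-2\Lie_\zeta\gamma+2C+2\alpha\gamma&-2\Lie_\zeta\gamma+2(\alpha+\theta)\gamma
\end{array}
\]
and
\[
s\Xi_0=\dv\zeta-\tfrac12(\alpha+\theta)'-2\alpha,\qquad s\Xi_i=\bigl(\dv C-\zeta'-2\zeta-\tfrac12D(\theta-\alpha)\bigr)_i .
\]
Subtract the second column from the first. Then add $4s\Xi_0$ to the first row and $2s\Xi_i$ to the second. The three rows become
\[
\cW\alpha-4\alpha,\qquad\cW\zeta-2\zeta,\qquad\cW C+2C-2\theta\gamma .
\]
This proves (iii).

(iv) By \eqref{master} and \eqref{slow} we have $\Box_h\psi-L_\phi\psi=\phi*v+\mathcal Q$. Next, $dF$ and $\delta_gF$ have the form $\Theta*\Theta$. The Levi-Civita connection of $g$ is $\tn+\cc\,\Theta$, and its curvature differs from that of $k_\phi$ by $\cc\,\Theta^{(2)}$. The Weitzenb\"ock formula therefore gives $\Box_hF-L_\phi F=\Theta^{(2)}*\Theta^{(2)}$. Applying $1-\Pi_\phi$ yields the same equation for $\chi$, because derivatives of $\Pi_\phi$ carry a factor $\partial\phi$ or $\partial^2\phi$. To conclude, use $L_\phi z=M_\phi z$ and
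\[
\Box_hz=-n^{-1}(\partial_s^2z+3s^{-1}\partial_sz)+s^{-2}\cc\,(z,Dz,D^2z)+v*\Theta^{(2)} .
\]

(v) The operator $d$ is the sum of its parts along the base and along $K$. Up to $\Theta*\Theta^{(2)}$, the form $\delta_gF$ is the sum of $-(\eta+h)^{\mu\nu}\iota_\mu\hn_\nu F$ and the $k_\phi$-codifferential of $F$. The projection $\Pi_\phi$ annihilates both parts along $K$. So $df^\alpha$ and $(\eta+h)^{\mu\nu}\iota_\mu\hn_\nu f^\alpha$ have the required form. These two equations give $\partial_sf=s^{-1}\cc\,(f,Df)+\Theta^{(2)}*\Theta^{(2)}$. Hence replacing $\eta+h$ by $\eta$ costs only $v*(f,Df)+\Theta^{(2)}*\Theta^{(2)}$.
\end{proof}

The point of (iii) and (v) is that their right hand sides contain no terms $u*u$ or $u*\Theta$.

\section{Linear estimates}

Put $\tau=\log s$ and $\ell=1+\log s$. The spectrum of $-\Delta$ on functions starts at $1$. By Kato's inequality,
\begin{equation}\label{poinc}
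\|a\|_0\le\|Da\|_0
\end{equation}
for tensors of every type.

\begin{lemma}\label{wave}
Let $(\cW-\mu_a)a=s^2S$, where the tensor type of $a$ and the constant $\mu_a$ are as in Lemma~\ref{struct}(iii).
\begin{enumerate}[(i)]
\item For all $j\ge0$,
\[
\|a\|_{j+1}+s\|\partial_sa\|_j\lesssim\frac\ell s\Bigl(\|a(1)\|_{j+1}+\|\partial_sa(1)\|_j+\int_1^s\sigma^2\|S\|_j\,d\sigma\Bigr).
\]
\item Suppose that $a$ is a function, $\mu_a=0$, and $S=S_0+S_1$ with $|S_0(s,x)|\le s^{-3}\varrho(x)^2$. Then
\[
s|a|_\infty\lesssim\|a(1)\|_3+\|\partial_sa(1)\|_2+\|\varrho\|_0^2+|\varrho|_\infty^2+\int_1^s\sigma^2\|S_1\|_2\,d\sigma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The field $y=sa$ satisfies $y''+Py=-s^3S$, where $P=-\Delta-1+\mu_a$. If $\mu_a\ge0$, then $P\ge0$ by \eqref{poinc}. For a trace-free symmetric tensor $C$, commuting derivatives gives
\[
\|DC\|_0^2\ge\int D_lC_{ij}D_iC_{lj}=\|\dv C\|_0^2+3\|C\|_0^2 .
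\]
So $P\ge0$ in that case too. Now (i) follows from Duhamel's formula and the bound $\sqrt{1+P}\,|\sin(t\sqrt P)|/\sqrt P\lesssim1+t$.

For (ii) we use Kirchhoff's formula on $\Hy$, see \cite{LP}:
\[
\mathcal K(t)b(x):=\frac{\sin(t\sqrt P)}{\sqrt P}\,b(x)=\frac1{4\pi\sinh t}\int_{\partial B(x,t)}b .
\]
We have $|\mathcal K(t)b|_\infty\lesssim\|b\|_2$ and $|\partial_t\mathcal K(t)b|_\infty\lesssim\|b\|_3$, uniformly in $t$. For $t\le1$ this is the Sobolev embedding. For $t\ge1$ it follows from Cauchy--Schwarz and the trace inequality $\|b\|_{L^2(\partial B(x,t))}\lesssim\|b\|_1$. These bounds handle the data and $S_1$. The contribution of $S_0$ is at most
\[
\int_0^\infty\mathcal K(t)\varrho^2(x)\,dt=\int_\Hy\frac{\varrho(x')^2\,dx'}{4\pi\sinh\operatorname{dist}(x,x')}\lesssim\|\varrho\|_0^2+|\varrho|_\infty^2 .\qedhere
\]
\end{proof}

The massless fluxes need a separate argument. Their co-closed part can grow relative to the rate $s^{-2}$ under the evolution equations, and the constraint which forbids this involves the operator curl, which has no spectral gap on $\Hy$. We make up for the missing gap by using the support of the flux.

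\begin{lemma}\label{flux}
Let $f$ be a $p$-form on Milne space whose support at time $s$ lies in a ball of radius $\lesssim\ell$. If $\|f(1)\|_1\le\eps^2$ and $\|(df,\delta f)\|_1\le\eps^2s^{-23/8}$, then $\|f\|_0\lesssim\eps^2s^{-15/8}\ell^2$.
\end{lemma}

\begin{proof}
By Hodge duality we may assume $p\le2$. Let $q$ denote any linear combination of components of $s^3(df,\delta f)$, so that $\|q\|_1\lesssim\eps^2s^{1/8}$. If $p=0$, then $D(s^2f)=q$, and \eqref{poinc} applies. If $p=2$, the electric and magnetic parts $e,b$ of $s^2f$ satisfy $e'=\operatorname{curl}b+q$ and $b'=-\operatorname{curl}e+q$. The $L^2$ energy estimate gives the claim.

Let $p=1$, and let $a$ and $b$ be the time and space parts of $s^2f$. Then
\[
a'+a-\dv b=q,\qquad b'-b-Da=q,\qquad\operatorname{curl}b=q .
\]
Put $J=\sqrt{-\Delta}\ge1$ on functions, and $c=-J^{-1}\dv b$. The pair $(a,c)$ solves a system with matrix
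\[
\mathfrak A=\begin{pmatrix}-1&-J\\J&1\end{pmatrix},\qquad\mathfrak A^2=1-J^2\le0,
\]
and with a source of size $\lesssim\eps^2s^{1/8}$ in $H^1$. Hence $\|e^{t\mathfrak A}\|\lesssim1+t$, and $\|a\|_0+\|\dv b\|_0\lesssim\eps^2s^{1/8}\ell$.

Let $r$ be the distance from the centre of the ball, and put $\mathcal T=b\otimes b-\frac12|b|^2\gamma$. Splitting $b$ into radial and tangential parts, we find
\[
-\langle\mathcal T,D(r\partial_r)\rangle=(r\coth r-\tfrac12)b_r^2+\tfrac12|b_\perp|^2\ge\tfrac12|b|^2 .
\]
Moreover $|\dv\mathcal T|\le|b|(|\dv b|+|\operatorname{curl}b|)$. Integration by parts gives $\|b\|_0\lesssim\ell\,(\|\dv b\|_0+\|\operatorname{curl}b\|_0)$, and the claim follows.
\end{proof}

The last lemma is applied at a fixed point of $\Hy$. It is a version of Klainerman's estimate along rays \cite{Kl}. We put $|z|_r=\|z\|_{H^{r+1}(K)}+\|\partial_sz\|_{H^r(K)}$.

\begin{lemma}\label{ode}
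Let $u(s)$ be small, with $\int|\partial_su|\,ds\le1$. If $\partial_s^2z+3s^{-1}\partial_sz+nM_\phi z=\mathcal R$, then for every integer $r\ge0$
\[
s^{3/2}|z(s)|_r\lesssim|z(1)|_r+\int_1^s\sigma^{3/2}\|\mathcal R\|_{H^r(K)}\,d\sigma .
\]
\end{lemma}

\begin{proof}
The field $y=s^{3/2}z$ solves $\partial_s^2y+nM_\phi y=s^{3/2}\mathcal R+\frac34s^{-2}y$. Put
\[
e=\langle M_\phi^r\partial_sy,\partial_sy\rangle_{L^2(k_\phi)}+n\langle M_\phi^{r+1}y,y\rangle_{L^2(k_\phi)} .
\]
By Lemma~\ref{mod} we have $e\simeq s^3|z|_r^2$. Since $M_\phi$ is self-adjoint and smooth in $\phi$, and $n$ is constant along $K$,
\[
\partial_se\lesssim(|\partial_su|+s^{-2})\,e+s^{3/2}\|\mathcal R\|_{H^r(K)}\,e^{1/2}.
\]
Gronwall's lemma finishes the proof.
\end{proof}

\section{Stability in the future of a hyperboloid}

We first prove the counterpart of Theorem~\ref{main} for data on $X$.

\begin{proposition}[Hyperboloidal stability]\label{hyp}
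Let $(K,k)$ and the flux system be as in Theorem~\ref{main}, and fix a ball $\mathcal B\subset\Hy$. There are $N$ and $\eps_0>0$ such that the following holds for $\eps\le\eps_0$. Consider data as in Lemma~\ref{local}, with $B$ supported in $\mathcal B\times K$ and
\[
\|g_\Sigma-(\gamma+k)\|_{N+1}+\|\II-\gamma\|_N+\|B\|_N\le\eps^2 .
\]
Then the solution exists on $[1,\infty)\times X$, is globally hyperbolic and future causally geodesically complete, and satisfies
\[
|h|_\infty\lesssim\eps s^{-1}\ell^{14},\qquad|\phi|_\infty\lesssim\eps s^{-1},\qquad|\psi|_\infty+|F|_\infty\lesssim\eps s^{-3/2}.
\]
\end{proposition}

\begin{remark}\
\begin{enumerate}[(i)]
\item Energy estimates near Milne metrics are due to Andersson and Moncrief \cite{AM}. Wang and Yuan \cite{WY} carried them out in unweighted Sobolev spaces on non-compact slices.
\item We let the top order energy grow at a rate which is essentially independent of $N$, and then interpolate. This device is taken from Rodnianski and Speck \cite{RS}. The hierarchy in Step~4 is in the spirit of LeFloch and Ma \cite{LM}.
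\end{enumerate}
\end{remark}

\begin{proof}[Proof of the proposition]
Put
\[
\kappa=\tfrac1{100},\qquad q=d+4,\qquad m=q+6,\qquad\beta=\frac{\kappa}{2m+2}.
\]
Step~2 produces a constant $\lambda_0\ge0$ which does not depend on $N$. Put $\lambda=\lambda_0+1$, and fix an even $N\ge2(\lambda+2)m/\kappa$. Implicit constants may depend on $N$ and $\mathcal B$, but not on $\eps$ or on the time of existence.

We use the weighted norms
\[
\wn a_r=\sum_{i+j\le r}s^{-\beta j}\|D^j\nabla^ia\|_0 .
\]
These are the Sobolev norms of $s^{2\beta}\gamma+k$, taken with a fixed measure. The geometry of these metrics is uniformly bounded, so elliptic estimates, interpolation and Moser's inequalities hold uniformly in $s$. In particular, if $u$ and $\Theta$ are bounded, then
\begin{equation}\label{moser}
\begin{aligned}
\wn{\cc\,a}_r&\lesssim\wn a_r+|a|_\infty\wn{(u,\Theta)}_r,\\
\wn{a*b}_r&\lesssim|a|_\infty\wn b_r+|b|_\infty\wn a_r+|a|_\infty|b|_\infty\wn{(u,\Theta)}_r .
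\end{aligned}
\end{equation}
In the Leibniz expansion of at most $r$ weighted derivatives of a product $ab$, the terms with at least one derivative on $a$ have $L^2$ norm
\begin{equation}\label{comm}
\lesssim\bigl(s^{-\beta}|Da|_\infty+|\nabla a|_\infty\bigr)\wn b_{r-1}+|b|_\infty\wn a_r .
\end{equation}

Write $U=\wn\Theta_N$ and $U_0=\wn u_N\le sU$. At $s=1$ we have $U\lesssim\eps^2$. We assume that on $[1,s_*)$
\begin{align}
U&\le\eps s^\lambda,\tag{B1}\\
\|f\|_0&\le\eps s^{-7/4},\tag{B2}\\
\|\Psi\|_0+|\Psi|_\infty+|\nabla\Psi|_\infty&\le\eps s^{-3/2},\tag{B3}\\
\|u\|_3+s\|\partial_su\|_0&\le\eps s^{-1+\beta},\tag{B4}\\
|\phi|_\infty&\le\eps s^{-1}.\tag{B5}
\end{align}
We will show that these bounds then hold with $\eps/2$ in place of $\eps$. By Lemma~\ref{local} and continuity, this gives global existence.

\medskip\noindent
\emph{Step 1: Consequences of the assumptions.}
We have $\|a\|_m\lesssim s^{\beta m}\|a\|_0^{1-m/N}\wn a_N^{m/N}$. Since $\beta(m+1)+(\lambda+2)m/N\le\kappa$, it follows that
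\begin{equation}\label{mid}
\|\Psi\|_m\lesssim\eps s^{-3/2+\kappa},\qquad\|f\|_m\lesssim\eps s^{-7/4+\kappa},\qquad\|v\|_m\lesssim\eps s^{-2+\kappa}.
\end{equation}
The space $H^{m-2}(X)$ is an algebra and embeds into $L^\infty$. So Lemma~\ref{struct}(ii) gives $\|\Theta^{(2)}\|_{m-2}\lesssim\eps s^{-3/2+\kappa}$. Together with (B3), (B4) and (B5) we also obtain
\begin{equation}\label{sup}
|\Theta|_\infty+|\bn\Theta|_\infty\lesssim\eps s^{-3/2},\qquad|\hn w|_\infty+s^{-\beta}|Dw|_\infty\lesssim\eps s^{-1}.
\end{equation}

By \eqref{moser}, \eqref{mid} and \eqref{sup}, the source in Lemma~\ref{struct}(iii) satisfies $\wn S_{N-1}\lesssim\eps s^{-3/2}U$. Apply Lemma~\ref{wave}(i) for each $j\le N-1$, multiply by $s^{-\beta(j+1)}$, and use $s^{-\beta j}\le\sigma^{-\beta j}$ under the integral. This gives
\begin{equation}\label{U0}
U_0\lesssim\|u\|_0+s^{-1-\beta}\ell\Bigl(\eps^2+\int_1^s\eps^2\sigma^{\lambda+1/2}d\sigma\Bigr)\lesssim\eps s^{\lambda+1/2}.
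\end{equation}

\medskip\noindent
\emph{Step 2: The top order energy.}
Let $\cD=L^i\Delta^j$ run over all operators with $2i+2j\le N$. Put $\varpi=s^{-2\beta j}$, and write $a_\cD=\cD a$. Elliptic estimates give $\sum_\cD\varpi\|a_\cD\|_0\simeq\wn a_N$. We claim that
\begin{equation}\label{equiv}
U^2\simeq\sum_\cD\varpi^2\bigl(\|\partial w_\cD\|_0^2+\langle M\psi_\cD,\psi_\cD\rangle_{L^2}+\|F_\cD\|_0^2\bigr).
\end{equation}
By \eqref{poinc} and the positivity of $M$, the right hand side is equivalent to the square of $\wn{(\partial w,s^{-1}w,\psi,\nabla\psi,F)}_N$. The splittings and \eqref{upi} convert these quantities into $\Theta$ and back. By \eqref{moser} the errors are $\lesssim\eps U+\eps s^{-3/2}U_0\lesssim\eps U$. This proves \eqref{equiv}.

Put
\[
\cE=(\eps s^{-1}+s^{-1-\beta})U+\eps s^{-3/2}U_0 .
\]
By \eqref{moser}, \eqref{sup} and (B5) we have $\wn{(\phi,\Theta)*\Theta}_N\lesssim\cE$. We next claim that
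\begin{equation}\label{top}
g^{\mu\nu}\partial_\mu\partial_\nu w_\cD+2g^{\mu A}\partial_\mu\nabla_A\psi_\cD+g^{AB}\nabla_A\nabla_B\psi_\cD+2\mathring R\psi_\cD=s^{-1}\Lambda w_\cD+\mathcal R_\cD,
\end{equation}
where
\begin{equation}\label{toperr}
\varpi\bigl(\|\mathcal R_\cD\|_0+\|dF_\cD\|_0+\|\delta_gF_\cD\|_0\bigr)\lesssim\cE .
\end{equation}
To see this, apply $\cD$ to Lemma~\ref{struct}(i) and to the flux equations. Write $g^{-1}=\hat g^{-1}+p$, so that
\[
\delta_gF=\delta_{\hat g}F-p^{ab}\iota_a\hn_bF+(\phi,\Theta)*F .
\]
The nonlinear terms $(\phi,\Theta)*\Theta$ have been estimated. There are three kinds of commutators.

First, $\cD$ commutes exactly with the operator $-\partial_s^2w+s^{-2}\Delta w-L\psi$, and with the parts of $d$ and $\delta_{\hat g}$ along $K$. Its commutators with $s^{-1}\Lambda$, $d$ and $\delta_{\hat g}$ come from the curvature of $\Hy$. They carry a factor $s^{-1}$, and contain at most $2j-1$ derivatives $D$ of $s^{-1}w$ or $F$. So they contribute $\lesssim s^{-1-\beta}U$.

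Second, derivatives may fall on $p$. The quantities multiplying $p$ have the form $\cc\,(\Theta,\bn\Theta)$, by Lemma~\ref{struct}(ii). By \eqref{comm} and \eqref{sup} these terms contribute $\lesssim\eps s^{-1}U+\eps s^{-3/2}U_0$.

Third, there are curvature terms multiplied by the undifferentiated $p$. Those with $p^{\mu\nu}$ involve only the curvature of $\Hy$, and contribute $\lesssim s^{-1}|w|_\infty U$. The others have the coefficient $p^{aA}=\cc\,(\phi,\psi)$, and contribute $\lesssim\eps s^{-1}U$ by (B5). This proves \eqref{toperr}.

Now define
\begin{align*}
E_\cD=\int_X&-g^{00}|\partial_sw_\cD|^2+g^{il}\langle\partial_iw_\cD,\partial_lw_\cD\rangle+2g^{iA}\langle\partial_i\psi_\cD,\nabla_A\psi_\cD\rangle\\
&+g^{AB}\langle\nabla_A\psi_\cD,\nabla_B\psi_\cD\rangle-2\langle\mathring R\psi_\cD,\psi_\cD\rangle+|\Pi\psi_\cD|^2 .
\end{align*}
Multiply \eqref{top} by $-2\partial_sw_\cD$ and integrate over $X$. In the terms containing $\psi_\cD$ we write $\partial_sw_\cD=\partial_s\psi_\cD+\cD\partial_sG$.

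Leaving aside $\cD\partial_sG$, the usual integrations by parts produce the derivative of $E_\cD$ without its last term. The errors contain a first derivative of $g$, which is $\lesssim\eps s^{-1}$, or come from $[\partial_s,s^{-1}D]=-s^{-2}D$. The derivative of the last term, multiplied by $\varpi^2$, is $\lesssim\cE U$, because $\Pi\psi=\phi*\psi$.

The terms with $\cD\partial_sG$ are integrated by parts along $K$. Since $k_\phi=k+\phi+O(|\phi|^2)$ and $L\phi=0$, we have $L\partial_sG=\phi*v$. Hence
\[
\varpi^2\bigl|\langle L\psi_\cD,\cD\partial_sG\rangle_{L^2}\bigr|=\varpi^2\bigl|\langle\psi_\cD,\cD L\partial_sG\rangle_{L^2}\bigr|\lesssim\cE U .
\]
In the remaining terms, whose coefficient is $p^{aA}$, we move one derivative $\nabla_A$ off $\psi_\cD$. As $\nabla\partial_sG=\cc\,v$ and $|p^{aA}|+|\nabla p^{aA}|\lesssim\eps s^{-1}$, they are also $\lesssim\cE U$.

Finally, \eqref{poinc} gives $\|\Lambda w_\cD\|_0\le C_0\|\partial w_\cD\|_0$, where $C_0$ denotes constants independent of $N$. Altogether,
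\[
\varpi^2\partial_sE_\cD\le C_0s^{-1}\varpi^2\|\partial w_\cD\|_0^2+C\,\cE U .
\]

For the fluxes we use the stress tensor
\[
\mathcal T_{ab}=\sum_i\Bigl(g(\iota_aF^i_\cD,\iota_bF^i_\cD)-\tfrac12g_{ab}\,g(F^i_\cD,F^i_\cD)\Bigr).
\]
Let $E'_\cD$ be $2s^{-3}$ times the integral of $\mathcal T(\partial_s,\nu)$ over the slice, with its induced volume. Then $E'_\cD=(1+O(\eps))\|F_\cD\|_0^2$. The divergence of $\mathcal T$ is bilinear in $F_\cD$ and $(dF_\cD,\delta_gF_\cD)$, and $|\Lie_{\partial_s}g|\le C_0s^{-1}$. The divergence theorem and \eqref{toperr} give
\[
\varpi^2\partial_sE'_\cD\le C_0s^{-1}\varpi^2\|F_\cD\|_0^2+C\,\cE U .
\]

Put $E=\sum_\cD\varpi^2(E_\cD+E'_\cD)$. Each summand differs by $O(\eps U^2)$ from the corresponding non-negative summand in \eqref{equiv}. Hence $E\simeq U^2$, and the right hand side of \eqref{equiv} is at most $2E$. The weights $\varpi$ are non-increasing, so their derivatives contribute at most $C\eps s^{-1}U^2$. Using \eqref{U0}, we arrive at
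\[
\partial_sE^{1/2}\le\bigl(\lambda_0s^{-1}+C\eps s^{-1}+Cs^{-1-\beta}\bigr)E^{1/2}+C\eps^2s^{\lambda-1},
\]
with $\lambda_0$ independent of $N$. If $C\eps\le\frac12$, Gronwall's lemma yields $U\lesssim\eps^2s^\lambda$. This improves (B1). Repeating the interpolation, we see that \eqref{mid} holds with $\eps$ replaced by $\eps_1=\eps^{1+m/N}$.

\medskip\noindent
\emph{Step 3: The massless fluxes.}
The flux equations are homogeneous, so $F$ vanishes outside the causal future of its initial support. Along a causal curve, the $\gamma$-speed of the projection to $\Hy$ is at most $s^{-1}(1+C\eps s^{-1+\beta})$. Hence $f$ is supported in a ball of radius $\lesssim\ell$. By Lemma~\ref{struct}(v) and Step~1 we have $\|(df,\delta f)\|_1\lesssim\eps^2s^{-3+2\kappa}$. Lemma~\ref{flux} gives $\|f\|_0\lesssim\eps^2s^{-15/8}\ell^2$. This improves (B2).

\medskip\noindent
\emph{Step 4: The massive fields and the massless metric fields.}
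The source in Lemma~\ref{struct}(iv) satisfies $\|\mathcal R\|_{q+4}\lesssim\eps_1s^{-3+2\kappa}$. For $x\in\Hy$ put
\[
\varrho(x)=\sum_{j\le2}\Bigl(|D^jz(1,x)|_q+\int_1^{s_*}\sigma^{3/2}\|D^j\mathcal R(\sigma,x)\|_{H^q(K)}\,d\sigma\Bigr).
\]
Since $H^2(\Hy)\subset L^\infty$, we have $\|\varrho\|_0+|\varrho|_\infty\lesssim\eps_1$.

Let $\xi_j(s,x)=s^{3/2}|D^jz|_{q-j}$. Differentiate the equation for $z$ up to twice along $\Hy$, and apply Lemma~\ref{ode}. The commutator with $nM_\phi$ is a product of derivatives of $u$ and of second order operators along $K$ applied to lower derivatives $D^iz$. Thus, at every point of $\Hy$,
\begin{equation}\label{xi}
\begin{gathered}
\xi_0\lesssim\varrho,\qquad\xi_1\lesssim\varrho+\int_1^s|Du|\,\xi_0\,d\sigma,\\
\xi_2\lesssim\varrho+\int_1^s\bigl((|D^2u|+|Du|^2)\,\xi_0+|Du|\,\xi_1\bigr)d\sigma .
\end{gathered}
\end{equation}
The first inequality controls all quantities in (B3) except those containing $s^{-1}D\psi$. These are controlled by \eqref{mid}. So (B3) holds with $C\eps_1$ in place of $\eps$, and is improved.

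Split the source in Lemma~\ref{struct}(iii) as $S=S_0+S_1$. Here $S_0$ consists of the terms which are quadratic in $(\psi,\partial_s\psi,\nabla\psi,\chi)$ and its first derivatives along $K$, with coefficients frozen at $u=0$, $\Theta=0$, $s^{-1}=0$. Every term of $S_1$ contains $v$, $f$ or an extra factor $s^{-1}$, or is cubic. By \eqref{mid} and the Sobolev embedding on $K$,
\begin{equation}\label{S01}
\|S_1\|_2\lesssim\eps^2s^{-25/8},\qquad|D^jS_0|\lesssim s^{-3}\sum_{i\le j}\xi_i\xi_{j-i}\quad(j\le2).
\end{equation}
We now alternate between \eqref{xi}, \eqref{S01} and Lemma~\ref{wave}(i).
\begin{itemize}
\item From $\xi_0\lesssim\varrho$ we get $\|S\|_0\lesssim\eps^2s^{-3}$. Hence $\|u\|_1+s\|\partial_su\|_0\lesssim\eps^2s^{-1}\ell^2$.
\item It follows that $\|\xi_1\|_0\lesssim\eps\ell^3$ and $\|S\|_1\lesssim\eps^2s^{-3}\ell^3$. Hence $\|u\|_2\lesssim\eps^2s^{-1}\ell^5$.
\item As $H^1(\Hy)\subset L^4$, it follows that $\|\xi_1\|_{L^4}\lesssim\eps\ell^6$. Then $\|\xi_2\|_0\lesssim\eps\ell^{12}$ and $\|S\|_2\lesssim\eps^2s^{-3}\ell^{12}$. Hence $\|u\|_3\lesssim\eps^2s^{-1}\ell^{14}$.
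\end{itemize}
This improves (B4). Finally $|S_0|\lesssim s^{-3}\varrho^2$, so Lemma~\ref{wave}(ii) gives $|\phi|_\infty\lesssim\eps^2s^{-1}$. This improves (B5). Global existence and the decay estimates follow.

\medskip\noindent
\emph{Step 5: Completeness.}
The metric $g$ is uniformly close to $\hat g$, and $X$ is complete. So the slices are Cauchy hypersurfaces, and $s\to\infty$ along every future inextendible causal curve. Let $P$ be the velocity of an affinely parametrized future causal geodesic. Then $|P|\lesssim P^0$. The Christoffel symbols of $\hat g$ can only decrease $P^0$. So \eqref{sup} gives $dP^0/ds\le C\eps s^{-1}P^0$. Therefore $P^0\lesssim s^{C\eps}$, and the affine length $\int ds/P^0$ is infinite.
\end{proof}

\section{Applications}\label{appl}

\begin{corollary}\label{sugra}
The conclusion of Theorem~\ref{main} holds for the bosonic equations of
\begin{enumerate}[(i)]
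\item eleven-dimensional supergravity, if $K$ is a closed $7$-manifold with holonomy $\mathrm G_2$;
\item type IIA and type IIB supergravity, if $K$ is a closed $6$-manifold with holonomy $\mathrm{SU}(3)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $K$ is spin and has a parallel spinor. It has no parallel $1$-forms, so $b_1(K)=0$ by Bochner's theorem. It remains to recognize the equations as flux systems.

In dimension eleven they are $dF_4=0$, $dF_7=-\frac12F_4\wedge F_4$, $F_7=*F_4$ and
\[
\Ric_{ab}=\tfrac1{12}\bigl(F_{acde}F_b{}^{cde}-\tfrac1{12}g_{ab}F_{cdef}F^{cdef}\bigr),
\]
where the last equation refers to $F_4$. Condition (C1) is immediate.

In dimension ten we use the Einstein frame. Let $\Phi$ be the dilaton. Put $P=d\Phi$, multiply the Neveu--Schwarz $3$-form by $e^{-\Phi/2}$, and multiply each Ramond--Ramond $p$-form field strength by $e^{(5-p)\Phi/4}$. Call the results $H_3$ and $F_p$. Here $p=2,4,6,8$ for type IIA and $p=1,3,5,7,9$ for type IIB. The dilaton now enters only through $P$. We have $*F_p=\pm F_{10-p}$ and
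\[
dP=0,\qquad dH_3=-\tfrac12P\wedge H_3,\qquad dF_p=\tfrac{5-p}4P\wedge F_p+H_3\wedge F_{p-2},
\]
where absent forms are zero. The form $d{*H_3}$ is a constant linear combination of $P\wedge*H_3$ and the $F_p\wedge F_{8-p}$. The form $d{*P}$ is one of $H_3\wedge*H_3$ and the $F_p\wedge F_{10-p}$. The Ricci tensor is quadratic in $P$, $H_3$ and the $F_p$. The flux equations are the Maurer--Cartan equations of a Lie superalgebra \cite{CJLP}, and (C1) is its Jacobi identity.

In all three theories, (C2) is conservation of the stress-energy tensor.
\end{proof}

\begin{remark}
The class of data contains non-zero fluxes. For example, in case (i) let $\Omega$ be the parallel $3$-form, and let $a$ be a small radial function supported in $\{0<r<R\}$. Take $B_4=da\wedge\Omega$, $B_7=0$, $\II=0$, and let the mass in the Schwarzschild data depend on $r$. The constraints reduce to a linear ordinary differential equation for $\mathfrak m(r)$, with $\mathfrak m(0)=0$, and $\mathfrak m$ is constant for $r\ge R$.
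\end{remark}

\section{Stability of the full spacetime}

We deduce Theorem~\ref{main} from Proposition~\ref{hyp}. The passage through a hyperboloid follows the strategy of Friedrich \cite{Fr}, and rests on the following standard fact.

\begin{theorem*}[Cauchy stability, see \cite{Ka}]
Consider a smooth solution of a quasilinear symmetric hyperbolic system on a compact lens-shaped region. All smooth data which are sufficiently close to its data in a high Sobolev norm have a unique solution on that region, and the solution depends continuously on the data in that norm.
\end{theorem*}

In the ordinary wave gauge, \eqref{sys} reduces to such a system, as in the proof of Lemma~\ref{local}. This also gives local uniqueness up to isometry.

\begin{proof}[Proof of Theorem~\ref{main}]
The system \eqref{sys} is invariant under $g\mapsto c^2g$, $F^i\mapsto c^{p_i-1}F^i$. So we may assume $R=\frac14$. In the vacuum consider the unit hyperboloid
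\[
\mathcal H_0=\{t=\sqrt{1+r^2}-\tfrac12\}\times K .
\]
It lies in $\{t>0\}$, and its part $r\ge4$ lies in $\{t\le r-\frac38\}$.

For small $\delta$, Cauchy stability gives a solution close to the vacuum on $\{0\le t\le6,\ r\le10\}\times K$. On the domain of dependence of $\{r>\frac14\}$, the solution is the product of the Schwarzschild metric with $k$, and $F=0$. We patch the two solutions together. On their overlap, Schwarzschild coordinates are close to the wave coordinates.

Put $\mathfrak f=1-2\mathfrak m/r$. In the Schwarzschild region consider the graph $t=t(r)$, $r\ge4$, defined by
\[
t(4)=\sqrt{17}-\tfrac12,\qquad\frac{dt}{dr}=\frac r{\mathfrak f\sqrt{\mathfrak f+r^2}} .
\]
Since $dt/dr<1/\mathfrak f$, it is spacelike and stays in the domain of dependence of $\{r>\frac14\}$. Its induced metric and its second fundamental form both equal
\[
\frac{dr^2}{\mathfrak f+r^2}+r^2g_{S^2}.
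\]
This tensor differs from $\gamma$ by $O(\mathfrak mr^{-3})$, together with all $\gamma$-derivatives. So the difference is $O(\mathfrak m)$ in every Sobolev space of $\gamma$.

Interpolate over $4\le r\le5$ between this graph, multiplied by $K$, and $\mathcal H_0$. We obtain a spacelike hypersurface $\mathcal H\cong X$. Its flux vanishes for $r\ge4$. If $N_0$ is large, the norm of its data in Proposition~\ref{hyp} tends to zero with $\delta$. Attach the solution given by that proposition to the region between $\{t=0\}$ and $\mathcal H$. By local uniqueness the result is a smooth solution. Every past inextendible causal curve in it reaches $\{t=0\}$, and the decay estimates hold in the future of $\mathcal H$.

A future inextendible causal geodesic which meets the future of $\mathcal H$ is complete by Proposition~\ref{hyp}. Any other one stays between $\{t=0\}$ and $\mathcal H$. The part $r\le5$ of that region is compact, so the geodesic eventually remains in the Schwarzschild part, and $t\to\infty$ along it. There $\mathfrak f\,\dot t$ is constant, so the geodesic is complete. The same argument with time reversed proves past completeness.
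\end{proof}

\begin{thebibliography}{99}
\bibitem{AKWW} B.~Ammann, K.~Kr\"oncke, H.~Wei\ss, F.~Witt, \emph{Holonomy rigidity for Ricci-flat metrics}, Math. Z. 291 (2019), 303--311.
\bibitem{ABWY} L.~Andersson, P.~Blue, Z.~Wyatt, S.-T.~Yau, \emph{Global stability of spacetimes with supersymmetric compactifications}, Anal. PDE 16 (2023), 2079--2107.
\bibitem{AM} L.~Andersson, V.~Moncrief, \emph{Einstein spaces as attractors for the Einstein flow}, J. Differential Geom. 89 (2011), 1--47.
\bibitem{CW} H.~Chen, J.~Wang, \emph{Global future existence for a nonlinear wave equation in a $(1+3+n)$-dimensional cosmological supersymmetric spacetime}, arXiv:2608.08719.
\bibitem{CJLP} E.~Cremmer, B.~Julia, H.~L\"u, C.~N.~Pope, \emph{Dualisation of dualities II: twisted self-duality of doubled fields and superdualities}, Nuclear Phys. B 535 (1998), 242--292.
\bibitem{DWW} X.~Dai, X.~Wang, G.~Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. 161 (2005), 151--176.
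\bibitem{Et} B.~Ettinger, \emph{Well-posedness of the equation for the three-form field in eleven-dimensional supergravity}, Trans. Amer. Math. Soc. 367 (2015), 887--910.
\bibitem{Fr} H.~Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. 107 (1986), 587--609.
\bibitem{HSW} C.~Huneau, A.~Stingo, Z.~Wyatt, \emph{The global stability of the Kaluza--Klein spacetime}, arXiv:2307.15267.
\bibitem{Ka} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975), 181--205.
\bibitem{Kl} S.~Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985), 631--641.
\bibitem{LP} P.~D.~Lax, R.~S.~Phillips, \emph{The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal. 46 (1982), 280--350.
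\bibitem{LM} P.~G.~LeFloch, Y.~Ma, \emph{The global nonlinear stability of Minkowski space for self-gravitating massive fields}, Comm. Math. Phys. 346 (2016), 603--665.
\bibitem{No} J.~Nordstr\"om, \emph{Ricci-flat deformations of metrics with exceptional holonomy}, Bull. Lond. Math. Soc. 45 (2013), 1004--1018.
\bibitem{Pe} R.~Penrose, \emph{On the instability of extra space dimensions}, in: The future of theoretical physics and cosmology, Cambridge Univ. Press, 2003, 185--201.
\bibitem{Ri} H.~Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. 173 (2008), 123--208.
\bibitem{RS} I.~Rodnianski, J.~Speck, \emph{On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data}, J. Eur. Math. Soc. 24 (2022), 167--263.
\bibitem{WY} J.~Wang, W.~Yuan, \emph{Global stability of the open Milne spacetime}, arXiv:2307.04405.
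\end{thebibliography}

\end{document}
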